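\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ok}{\overline{k}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Mordell--Lang and bounded height for automorphism groups of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Mordell--Lang theorem for the full automorphism group of a K3 surface: an orbit meets an irreducible curve in finitely many orbits of the stabilizer of that curve.
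This follows from a bounded height theorem for the points that automorphisms move from one given curve to another.
We also obtain a version for hyperk\"ahler manifolds, and finite generation of the automorphism groups of many blow-ups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let a group $\Gamma$ act on an algebraic variety $X$, and let $Y$ be a subvariety.
The Mordell--Lang problem is to describe the intersection of $Y$ with an orbit of $\Gamma$.
One expects that only symmetry can produce infinitely many intersection points.
For finitely generated groups of translations of a complex abelian variety this is a theorem of Faltings \cite{Fal94}, and for one automorphism of a complex variety it is a theorem of Bell--Ghioca--Tucker \cite{BGT}.
Ghioca--Tucker--Zieve \cite{GTZ} raised the problem for several commuting maps and showed that the expectation can then be wrong.
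For noncommutative groups it is easy to violate: $\mathrm{SL}_3(\mathbb Z)$ is transitive on $\bP^2(\mathbb Q)$, whereas most rational plane curves have no symmetry at all.

We solve the problem for the full automorphism group of a K3 surface, a group that is often a lattice in the isometries of a hyperbolic space.
The method comes from the construction by Filip--Tosatti \cite{FT} of canonical heights on the boundary of the ample cone, which controls the heights along all automorphisms at once.

\subsection{Main results}

The varieties that we allow are listed in \S\ref{sssec:standing}.
They include every projective K3 surface in characteristic other than $2$ and $3$, and every complex Enriques surface.
We write $\Gamma=\Aut(X)$, and $\Gamma_C$ for the subgroup that maps a curve $C$ to itself.

\begin{theoremintro}[Mordell--Lang]\label{thmi:ML}
Let $X$ be a K3 or Enriques surface, $C\subset X$ an irreducible curve, and $p\in X$ a point.
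Then $C\cap\Gamma p$ is a finite union of $\Gamma_C$-orbits.
In particular, it is finite if $C^2>0$.
\end{theoremintro}

\noindent
Equivalently, $\{\gamma\in\Gamma\colon\gamma p\in C\}$ is a finite union of double cosets $\Gamma_C\,\gamma\,\Stab(p)$, which also describes the returns to $C$ under any subgroup or subsemigroup.
The group $\Gamma_C$ cannot be left out, as a fiber of an elliptic fibration with a translation of infinite order shows.
Theorem~\ref{thm:ML} contains the proof, together with a uniform statement: among orbits of points of bounded degree, all but finitely many meet $C$ in at most \emph{one} $\Gamma_C$-orbit.

Theorem~\ref{thmi:ML} is a consequence of a result about all algebraic points.
Suppose that the data are defined over a number field $k$, or more generally a finitely generated field, and let $h$ be a height for an ample class.

\begin{theoremintro}[Bounded height]\label{thmi:BH}
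Let $C,C'$ be irreducible curves on a K3 or Enriques surface.
There is a constant $B$ with the following property.
If $x\in C(\ok)$ and $\gamma\in\Gamma$ satisfy $\gamma x\in C'$ and $\gamma C\neq C'$, then
\[
h(gx)\leq B\quad\text{and}\quad h(g'\gamma x)\leq B\qquad\text{for some }g\in\Gamma_C,\ g'\in\Gamma_{C'}.
\]
\end{theoremintro}

\noindent
This is proved in \S\ref{sssec:proofBH}.
When $C^2>0$ the group $\Gamma_C$ is finite, so the points where $C$ crosses the other curves in the orbit of $C'$ form a set of bounded height.

\subsubsection*{Higher dimensions}
Call an irreducible subvariety $Y$ of dimension $r\geq1$ \emph{nondegenerate} if $\alpha^r\cdot Y>0$ for every nonzero real nef divisor class $\alpha$ that is isotropic for the Beauville--Bogomolov form.
In a hyperk\"ahler manifold of dimension $2n$, every irreducible complete intersection of ample divisors of dimension $r\leq n$ is nondegenerate.

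\begin{theoremintro}[Non-density]\label{thmi:HK}
Let $X$ be a hyperk\"ahler manifold as in \S\ref{sssec:standing} and let $Y\subset X$ be nondegenerate.
There is a dense Zariski open subset of $Y$ that meets every orbit of $\Aut(X)$ in a finite set.
\end{theoremintro}

\noindent
A uniform version is proved as Theorem~\ref{thm:HK}.

\subsubsection*{Height vectors}
The heights of a point $x$ with respect to all line bundles can be collected into one vector $H(x)$ in the real N\'eron--Severi space.
Let $\norm{\gamma}$ be the operator norm of $\gamma$ on that space.
All our results rest on the following estimate (Theorem~\ref{thm:estimate}).

\begin{theoremintro}[Linearization of heights]\label{thmi:estimate}
There is a constant $M$ such that
\[
|H(\gamma x)-\gamma H(x)|\leq M\norm{\gamma}\qquad\text{for all }\gamma\in\Gamma\text{ and }x\in X(\ok).
\]
\end{theoremintro}

\noindent
For a point of large height on a curve $C$, the vector $H(x)$ is nearly proportional to the class of $C$.
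The estimate then shows that $\gamma$ multiplies the height of $x$ by roughly the degree of $\gamma C$.
Thus $x$ is close to being the lowest point of its orbit, and an orbit has few such points.

\subsection{Applications of the main results}

\subsubsection*{Specialization}
Silverman proved that the points of a multisection at which a non-torsion fiberwise translation has finite order form a set of bounded height \cite{Sil83}.
He proved the same for the periodic points of a hyperbolic automorphism of certain K3 surfaces, away from its periodic curves \cite{Sil91}.
On a curve of positive self-intersection, one bound works for all automorphisms (Corollary~\ref{cor:specialization}):

\begin{theoremintro}[Stabilizers along a curve]\label{thmi:spec}
Let $C$ be an irreducible curve with $C^2>0$ on a K3 or Enriques surface.
Outside a subset of $C(\ok)$ of bounded height, an automorphism that fixes a point of $C$ fixes $C$ pointwise.
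\end{theoremintro}

\subsubsection*{Finite generation}
Following Lesieutre \cite{Les}, Dinh and Oguiso \cite{DO} found a blow-up of a K3 surface whose automorphism group is discrete and not finitely generated; see \cite{DOYZ} for a recent rational example.
The centers of their blow-up lie over smooth rational curves.
For blow-ups at distinct points, such curves are the only obstruction (Theorem~\ref{thm:fg}):

\begin{theoremintro}[Automorphisms of blow-ups]\label{thmi:fg}
Blow up a K3 or Enriques surface at finitely many distinct points, none of which lies on a smooth rational curve.
The automorphism group of the resulting surface is finitely generated.
\end{theoremintro}

\subsection{Context and related works}

\subsubsection*{Relation to the work of Filip--Tosatti}
The idea behind Theorem~\ref{thmi:estimate} is theirs \cite[\S2.1, \S4.2, \S6]{FT}.
One follows a hyperbolic geodesic, treats each excursion into a cusp as a single parabolic letter, and adds up the errors of the letters in a geometric series.
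For K3 surfaces over number fields without $(-2)$-curves, the estimate is essentially their bound on normalized potentials.
We need only an upper bound for the parabolic letters, not a limit.
This avoids their preferred heights and gives a short proof in the generality that we require.
Intersections of orbits with subvarieties are not considered in \cite{FT}.

Height vectors were introduced by Baragar \cite{Bar}.
The passage from the cone theorem to geometric finiteness, which underlies \S\ref{ssec:cones}, is known; see for instance \cite{Kik}.

\subsubsection*{Relation to work on the Mordell--Lang problem}
The $p$-adic method of \cite{BGT} treats cyclic groups.
Already for commuting maps, return sets can be as complicated as solution sets of exponential Diophantine equations \cite{SY}.
Xie--Yang \cite{XY} compare growth rates of heights to study a single map in arbitrary characteristic.
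We know of no earlier Mordell--Lang theorem for a non-elementary group of automorphisms of a K3 surface.

An orbit consists of points over one finitely generated field.
So in characteristic zero, and for curves of geometric genus at least $2$, Theorem~\ref{thmi:ML} also follows from the Mordell conjecture.
That argument does not apply to curves of genus $0$ or $1$, of which every complex K3 surface has infinitely many \cite{CGL}.
It does not give Theorem~\ref{thmi:BH}, and its counterpart for Theorem~\ref{thmi:HK} would require the Bombieri--Lang conjecture.
Our proofs use no Diophantine approximation.

\subsubsection*{Relation to work on unlikely intersections}
Theorem~\ref{thmi:BH} is modeled on the bounded height theorem of Bombieri--Masser--Zannier for curves in tori \cite{BMZ}.
Comparing heights on a curve with degrees is the method of Manin--Demjanenko \cite[\S5.2]{Ser}, and the compactness argument in \S\ref{sec:HK} is in the spirit of Habegger \cite{Hab}.
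Finite orbits of large groups, that is, the Manin--Mumford side of the subject, are studied by Cantat--Dujardin \cite{CD} and by Dolce--Tropeano--Amerik \cite{DTA}.

\subsection{Assumptions}

\subsubsection{Standing assumptions}\label{sssec:standing}
The variety $X$ is defined over an algebraically closed field $\bK$ and is one of the following:
\begin{itemize}
\item[(a)] a projective K3 surface, with $\operatorname{char}\bK\neq2,3$;
\item[(b)] an Enriques surface, with $\bK=\mathbb C$;
\item[(c)] a projective irreducible hyperk\"ahler manifold with $\bK=\mathbb C$ and $b_2\geq6$, on which every nef isotropic line bundle is semiample.
\end{itemize}
The conditions in (c) hold for all known deformation types.
Proofs of semiampleness in general have recently been announced \cite{EM,OAI}; we keep it as a hypothesis.

\subsubsection{What is not covered}
We do not treat rational surfaces, for which the cone theorem used below can fail.
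In dimension $2n\geq4$ we say nothing about degenerate subvarieties.
Our uniform bounds depend on the degree of the point over $k$, and we do not know whether this is necessary.

\section{Geometry of the nef cone}\label{sec:geometry}

\subsubsection*{Outline of section}
In \S\ref{ssec:cones} we show that nef classes outside certain horoballs stay near one orbit.
This is used in \S\ref{ssec:words} to cut an automorphism into bounded and parabolic letters, and in \S\ref{ssec:cosets} to find short elements in the cosets of the stabilizer of a curve.

We write $a\lesssim b$ if $a\leq Mb$ for a constant $M$ that may depend on the fixed data, but not on the automorphisms or points under consideration.

\subsection{Cones and horoballs}\label{ssec:cones}

\subsubsection{Setup}
Let $N$ be $\Pic(X)$ modulo torsion and let $V=N\otimes\bR$.
Write $u.v$ for the intersection form, or the Beauville--Bogomolov form in case (c).
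It is integral on $N$ and has signature $(1,\dim V-1)$.
The group $\Gamma$ acts on $V$ isometrically, by pushforward.
Let $\cE$ be the set of primitive nef classes $E\in N$ with $E.E=0$.
We use three facts.
\begin{itemize}
\item[(A1)] The kernel of the action of $\Gamma$ on $N$ is finite.
Indeed, it preserves an ample class and $X$ has no nonzero vector fields.
\item[(A2)] There are finitely many primitive nef classes $v_j\in N$ such that the $\Gamma$-translates of the cone they span cover the ample cone.
This is the cone theorem: see \cite{Ste,LM} for (a), \cite{Nam} for (b), and \cite{AV} for (c).
\item[(A3)] For $E\in\cE$, a positive multiple of $E$ is the pullback of an ample class by a morphism $\pi_E\colon X\to S_E$ with connected fibers onto a normal projective variety.
In case (a), $\pi_E$ is an elliptic fibration over $\bP^1$ with fiber class $E$ \cite[Ch.~2]{Huy}.
In case (b), it is an elliptic fibration over $\bP^1$ with fiber class $2E$ and two multiple fibers.
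\end{itemize}

\subsubsection{Hyperbolic space}
Fix an ample class $L\in N$ and put $o=L/\sqrt{L.L}$.
The classes $z$ with $z.z=1$ and $z.o>0$ form a hyperbolic space, with $\cosh d(z,z')=z.z'$.
The nef classes in it form a closed, convex, $\Gamma$-invariant subset $\cA$.

Give $V$ the Euclidean norm $|v|^2=2(o.v)^2-v.v$.
Then $|u.v|\leq|u||v|$ and
\begin{equation}\label{eq:norms}
\norm{\gamma}=\norm{\gamma^{-1}}=e^{d(o,\gamma o)},\qquad z'.v\leq e^{d(z,z')}\,z.v\quad\text{for nef }v.
\end{equation}
By (A1), only finitely many $\gamma\in\Gamma$ have $\norm\gamma$ below a given bound.
Likewise, only finitely many $v\in N$ have a given value of $v.v$ and $|o.v|$ below a given bound.

\subsubsection{Thick classes}
Let $E\neq E'$ be in $\cE$ and let $z\in\cA$.
Write $z=aE+bE'+u$ with $u$ orthogonal to $E$ and $E'$.
Since $u.u\leq0$ we have $2ab\,E.E'\geq1$, and therefore
\begin{equation}\label{eq:disjoint}
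(z.E)(z.E')=ab\,(E.E')^2\geq\tfrac12E.E'\geq\tfrac12.
\end{equation}
Put $\ve=\min\big(\tfrac12,(L.L)^{-1/2}\big)$, and call $z\in\cA$ \emph{thick} if $z.E\geq\ve$ for all $E\in\cE$.
The points of $\Gamma o$ are thick.
By \eqref{eq:disjoint}, so is every $z\in\cA$ with $z.E=\ve$ for some $E\in\cE$.

\begin{proposition}[Cocompactness]\label{prop:thick}
There is $R>0$ such that every $z\in\cA$ with $z.E\geq\ve/2$ for all $E\in\cE$ lies within distance $R$ of $\Gamma o$.
\end{proposition}

\begin{proof}
Moving $z$ slightly and using \eqref{eq:norms}, we may assume that it is ample and that $z.E\geq\ve/4$ for all $E\in\cE$.
By (A2), after applying an element of $\Gamma$ we have $z=\sum a_jv_j$ with $a_j\geq0$.
Then $1=\sum a_j\,z.v_j$.
If $v_j.v_j>0$ then $z.v_j\geq1$, and otherwise $v_j\in\cE$ and $z.v_j\geq\ve/4$.
Hence $a_j\leq4/\ve$ for all $j$, so $z$ lies in a bounded set.
\end{proof}

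\subsection{Words along geodesics}\label{ssec:words}

\begin{proposition}[Cusp groups]\label{prop:cusp}
The stabilizer of each $E\in\cE$ has a subgroup $P_E$ of finite index with the following properties.
\begin{itemize}
\item[(i)] $\pi_E\circ\sigma=\pi_E$ for all $\sigma\in P_E$.
\item[(ii)] Every subgroup of $P_E$ is finitely generated.
\item[(iii)] Fix a finite symmetric generating set of $P_E$.
Every $\sigma\in P_E$ is a word of length $\lesssim\norm\sigma^{1/2}$, and every word of length $\ell$ acts on $E^\perp$ with norm $\lesssim1+\ell$.
\end{itemize}
\end{proposition}

\begin{proof}
The lattice $(E^\perp\cap N)/\mathbb ZE$ is negative definite, so a subgroup $P\subset\Stab(E)$ of finite index acts trivially on it.
Choose an isotropic $E'\in V$ with $E.E'=1$, and let $W$ be the orthogonal complement of $E$ and $E'$.
Each $\sigma\in P$ acts by
\[
\sigma w=w-(w.\xi)E\quad(w\in W),\qquad\sigma E'=E'+\xi-\tfrac12(\xi.\xi)E
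\]
for a unique $\xi=\xi(\sigma)\in W$.
The map $\xi$ is a homomorphism with finite kernel and discrete image.
So all subgroups of $P$ are finitely generated, and in any of them the word length of $\sigma$ is $\lesssim1+|\xi(\sigma)|$.
The formulas show that $1+|\xi(\sigma)|^2\lesssim\norm\sigma$, and that $\sigma$ acts on $E^\perp$ with norm $\lesssim1+|\xi(\sigma)|$.
Thus (ii) and (iii) hold for every subgroup of $P$.
It remains to see that $P$ acts on $S_E$ through a finite group; we then let $P_E$ be the kernel.

Let $X$ be a surface.
The action on $S_E=\bP^1$ preserves the $j$-invariant of the fibers, so it is finite unless $j$ is constant.
If $j$ is constant, every singular fiber has Euler number at most $10$, and the multiple fibers have smooth support.
The Euler numbers add up to $24$ in case (a) and $12$ in case (b).
Counting the two multiple fibers in case (b), we find a finite invariant subset of $\bP^1$ with at least three points.
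So the action is again finite.

In case (c) we use a theorem of Lo Bianco \cite{LB}: if an automorphism of a projective manifold of nonnegative Kodaira dimension permutes the fibers of a rational fibration, and induces on the base an automorphism that preserves a big line bundle, then the induced automorphism has finite order.
We apply it to an equivariant resolution of $S_E$.
The image of $P$ in $\Aut(S_E)$ is then a finitely generated, finite-by-abelian torsion group, hence finite.
\end{proof}

\begin{proposition}[Adapted words]\label{prop:words}
There are finite sets $F\subset\Gamma$ and $\cE_0\subset\cE$ with the following property.
Let $\gamma\in\Gamma$, let $T=d(o,\gamma o)>0$, and let $z\colon[0,T]\to\cA$ be the geodesic from $o$ to $\gamma o$.
Then there are times $0=t_0<\dots<t_m=T$ and elements $1=\gamma_0,\gamma_1,\dots,\gamma_m=\gamma$ such that:
\begin{itemize}
\item[(i)] $t_i-t_{i-1}\geq1$ for $1\leq i<m$;
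\item[(ii)] $d(\gamma_io,z(t_i))\leq R$ for all $i$;
\item[(iii)] each letter $s_i=\gamma_{i-1}^{-1}\gamma_i$ lies in $F$, or in $P_EF$ for some $E\in\cE_0$.
\end{itemize}
In particular, $\Gamma$ is finitely generated.
\end{proposition}

\begin{proof}
We choose the times so that every $z(t_i)$ is thick.
Given $t_{i-1}<T$, put $u=\min(t_{i-1}+1,T)$.
If $z(u)$ is thick, let $t_i=u$.
Otherwise $z(u).E<\ve$ for some $E\in\cE$, and we let $t_i$ be the first time after $u$ at which $z(t_i).E=\ve$.
Such a time exists because $z(T)$ is thick.
This gives (i), and Proposition~\ref{prop:thick} provides elements $\gamma_i$ that satisfy (ii).

In the first case $d(o,s_io)\leq2R+1$, so $s_i$ lies in a fixed finite set.
In the second case, \eqref{eq:norms} shows that both $E_1=\gamma_{i-1}^{-1}E$ and $E_2=\gamma_i^{-1}E$ belong to the finite set
\[
\cE_0=\{E''\in\cE\colon o.E''\leq e^{R+1}\ve\}.
\]
Moreover $s_iE_2=E_1$.
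The elements that map $E_2$ to $E_1$ form finitely many cosets $P_{E_1}\varphi$.
We put representatives $\varphi$ into $F$, for all pairs in $\cE_0$, and obtain (iii).
The stabilizer of $o$ is finite, so the last assertion follows from Proposition~\ref{prop:cusp}.
\end{proof}

\subsection{Cosets of the stabilizer of a curve}\label{ssec:cosets}

\subsubsection{Setup}
Here $X$ is a surface and $C$ is an irreducible curve of class $c$.
There are three cases.
If $c.c>0$, then $\Stab(c)$ is finite.
If $c.c=0$, then $c$ is a multiple of some $E\in\cE$, the curve $C$ is the support of a fiber of $\pi_E$, and $P_E\subset\Gamma_C$.
Otherwise $c.c=-2$, and $C$ is a smooth rational curve, the only curve in its class.
In all cases $\Gamma_C$ has finite index in $\Stab(c)$.

Call $\gamma$ \emph{$C$-reduced} if $\norm\gamma\leq\norm{\gamma g}$ for all $g\in\Gamma_C$.
Every coset $\gamma\Gamma_C$ contains such an element.

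\begin{proposition}[Reduced elements stretch the curve]\label{prop:reduced}
If $\gamma$ is $C$-reduced, then $\norm\gamma\lesssim o.\gamma c$.
\end{proposition}

\begin{proof}
Put $z=\gamma^{-1}o$.
Then $z$ is thick, $z.c=o.\gamma c$, and $\norm{\gamma g}=e^{d(z,go)}$.
Because $\Gamma_C$ has finite index in $\Stab(c)$, it suffices to find $g\in\Stab(c)$ with $e^{d(z,go)}\lesssim z.c$.
If $c.c>0$, then $z.c=\sqrt{c.c}\,\cosh d(z,c/\sqrt{c.c})$ and we take $g=1$.

In the other two cases we construct $w\in\cA$ such that
\begin{equation}\label{eq:w}
e^{d(z,w)}\lesssim z.c,\qquad w.E\geq\ve/2\quad\text{for all }E\in\cE.
\end{equation}
Suppose that $c$ is a multiple of $E_0\in\cE$.
Let $w$ be the point with $w.E_0=\ve$ on the geodesic ray from $z$ to $E_0$.
It is nef and thick, and $e^{d(z,w)}=z.E_0/\ve$.
So \eqref{eq:w} holds.

Suppose that $c.c=-2$.
Put $a=z.c$, which is at least $(L.L)^{-1/2}$, and
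\[
w=\frac{z+\frac a2c}{\sqrt{1+a^2/2}}.
\]
Then $w.w=1$ and $w.c=0$.
The class $w$ is nef, since $z$ and $c$ are nonnegative on every other irreducible curve.
Also $\cosh d(z,w)=\sqrt{1+a^2/2}\leq1+a\lesssim a$.
Now let $E\in\cE$.
If $c.E\geq1$, then
\[
w.E\geq\frac{\ve+a/2}{1+a}\geq\ve.
\]
If $c.E=0$, then $C$ lies in a fiber of $\pi_E$, so $a\leq2\,z.E$ by (A3), and
\[
w.E\geq\frac{z.E}{1+2\,z.E}\geq\frac\ve2.
\]
This proves \eqref{eq:w}.

By Proposition~\ref{prop:thick} there is $\beta\in\Gamma$ with $d(w,\beta o)\leq R$.
The number $o.\beta^{-1}c=\beta o.c$ is bounded.
This follows from \eqref{eq:norms} when $c.c=0$.
When $c.c=-2$, it follows because $\beta o$ is within distance $R$ of the hyperplane $c^\perp$.
Hence $\beta^{-1}c=\varphi c$ for some $\varphi$ in a finite subset of $\Gamma$ that depends only on $C$.
The element $g=\beta\varphi$ fixes $c$, and $d(z,go)\leq d(z,w)+R+d(o,\varphi o)$.
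We conclude by \eqref{eq:w}.
\end{proof}

\section{Height vectors}\label{sec:heights}

\subsubsection*{Outline of section}
After fixing conventions in \S\ref{ssec:machine}, we prove Theorem~\ref{thmi:estimate} in \S\ref{ssec:estimate}, first for the letters of an adapted word and then for the whole word.

\subsection{The height machine}\label{ssec:machine}

\subsubsection{Setup}\label{sssec:field}
Let $k\subset\bK$ be a finitely generated field over which $X$, generators of $\Pic(X)$, all elements of $\Gamma$, and the subvarieties under discussion are defined.
Such a field exists because $\Gamma$ is finitely generated.
Automorphisms then preserve the degree $[k(x):k]$ of a point $x\in X(\ok)$.

We use Weil heights if $k$ is a number field or has positive characteristic \cite{Lan}, and otherwise the heights of Moriwaki for a big polarization \cite{Mor}.
To a line bundle $D$ on a projective variety over $\ok$ they attach a function $h_D$, defined up to a bounded function, with these properties:
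\begin{itemize}
\item[(H1)] $h_D$ is additive in $D$ and compatible with pullback, up to bounded functions.
\item[(H2)] $h_D$ is bounded below outside the zero set of any section of a positive multiple of $D$.
It is bounded below everywhere if $D$ is ample.
\item[(H3)] If $D$ is ample, only finitely many points have bounded degree and bounded $h_D$.
\end{itemize}

\subsubsection{The height vector}
Choose heights for a basis $D_j$ of $N$, and define $H(x)\in V$ by $D_j.H(x)=h_{D_j}(x)$.
For every $D\in V$, the function $D.H$ is a height for $D$.
Adding a constant multiple of $o$ to $H$, we may assume that
\[
h:=o.H\geq1.
\]
Put
\[
\Delta_\gamma(x)=H(\gamma x)-\gamma H(x),\qquad e(\gamma)=\sup_{x\in X(\ok)}|\Delta_\gamma(x)|.
\]
By (H1), each $e(\gamma)$ is finite.
From the definition,
\begin{equation}\label{eq:cocycle}
\Delta_{\gamma\gamma'}(x)=\Delta_\gamma(\gamma'x)+\gamma\Delta_{\gamma'}(x),\qquad\text{so}\quad e(\gamma\gamma')\leq e(\gamma)+\norm\gamma\,e(\gamma').
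\end{equation}

\subsection{The uniform estimate}\label{ssec:estimate}

\begin{proposition}[Parabolic letters]\label{prop:parabolic}
Fix $E\in\cE$.
Then $e(\sigma)\lesssim\norm\sigma$ for $\sigma\in P_E$.
\end{proposition}

\begin{proof}
By (A3) and Proposition~\ref{prop:cusp}(i), the class $E$ has a height that is pulled back from $S_E$, and is therefore exactly $P_E$-invariant.
Adding a bounded function to $H$ changes $e(\sigma)$ by $\lesssim\norm\sigma$.
So we may assume, for this proof, that $E.H$ is $P_E$-invariant.
Since $P_E$ fixes $E$, it follows that $\Delta_\sigma(x)\in E^\perp$ for all $\sigma\in P_E$ and all $x$.

Write $\sigma=\sigma_1\cdots\sigma_\ell$ in the fixed generators, with $\ell\lesssim\norm\sigma^{1/2}$.
By \eqref{eq:cocycle},
\[
\Delta_\sigma(x)=\sum_{j=1}^\ell\sigma_1\cdots\sigma_{j-1}\,\Delta_{\sigma_j}(\sigma_{j+1}\cdots\sigma_\ell x).
\]
The vectors $\Delta_{\sigma_j}(\cdot)$ are bounded and lie in $E^\perp$.
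By Proposition~\ref{prop:cusp}(iii), the $j$-th term has norm $\lesssim j$.
Thus $e(\sigma)\lesssim\ell^2\lesssim\norm\sigma$.
\end{proof}

\begin{theorem}[Linearization of heights]\label{thm:estimate}
We have $e(\gamma)\lesssim\norm\gamma$ for all $\gamma\in\Gamma$.
In particular, there is a constant $M$ such that for all $\gamma\in\Gamma$ and $x\in X(\ok)$,
\begin{equation}\label{eq:main}
\big|h(\gamma x)-(\gamma^{-1}o).H(x)\big|\leq M\norm\gamma.
\end{equation}
\end{theorem}

\begin{proof}
Only finitely many elements fix $o$, so we may assume that Proposition~\ref{prop:words} applies, and write $\gamma=s_1\cdots s_m$.
Every letter satisfies $e(s_i)\lesssim\norm{s_i}$.
This is clear for letters in $F$.
For $s_i=\sigma\varphi$ with $\sigma\in P_E$, $E\in\cE_0$ and $\varphi\in F$, it follows from Proposition~\ref{prop:parabolic}, since
\[
e(\sigma\varphi)\leq e(\sigma)+\norm\sigma\,e(\varphi)\lesssim\norm\sigma\lesssim\norm{\sigma\varphi}.
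\]
By Proposition~\ref{prop:words}(ii), we have $\norm{\gamma_{i-1}}\leq e^{t_{i-1}+R}$ and $\norm{s_i}\leq e^{t_i-t_{i-1}+2R}$.
Therefore \eqref{eq:cocycle} gives
\[
e(\gamma)\leq\sum_{i=1}^m\norm{\gamma_{i-1}}\,e(s_i)\lesssim\sum_{i=1}^me^{t_i}\lesssim e^T=\norm\gamma,
\]
where the last inequality uses Proposition~\ref{prop:words}(i).
Pairing $\Delta_\gamma(x)$ with $o$ gives \eqref{eq:main}.
\end{proof}

\section{Orbits and curves}\label{sec:curves}

\subsubsection*{Outline of section}
Throughout this section $X$ is a surface.
In \S\ref{ssec:expansion} we show that a reduced automorphism multiplies large heights on a curve by a factor comparable to its norm.
Theorems~\ref{thmi:BH} and~\ref{thmi:ML} are deduced in \S\ref{ssec:ML}.

\subsection{Expansion of heights on a curve}\label{ssec:expansion}

\subsubsection{Setup}
Let $C$ be an irreducible curve of class $c$, and for $x\in C(\ok)$ write
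\[
H(x)=\frac{h(x)}{o.c}\,c+r(x).
\]
The remainder is small, by a classical argument.
Given $D\in V$, the class $D_0=D-\frac{D.c}{o.c}\,o$ has degree zero on $C$, and $D.r(x)=D_0.H(x)$.
For each $\eta>0$ both classes $\eta o\pm D_0$ are ample on $C$, so their heights are bounded below on $C(\ok)$.
Letting $D$ run over a basis, we find for every $\eta>0$ a constant $M_\eta$ such that
\begin{equation}\label{eq:neron}
|r(x)|\leq\eta\,h(x)+M_\eta\qquad\text{for all }x\in C(\ok).
\end{equation}

\begin{proposition}[Height inequality]\label{prop:expansion}
There are constants $\kappa,B_0>0$ such that
\[
h(\gamma x)\geq\kappa\norm\gamma\,h(x)
\]
whenever $\gamma$ is $C$-reduced, $x\in C(\ok)$ and $h(x)\geq B_0$.
\end{proposition}

\begin{proof}
Put $z=\gamma^{-1}o$, so that $|z|\leq\norm\gamma$.
By Proposition~\ref{prop:reduced} there is $\kappa>0$, independent of $\gamma$, with $z.c\geq3\kappa\norm\gamma\,(o.c)$.
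Use \eqref{eq:main}, and then \eqref{eq:neron} with $\eta=\kappa$:
\[
h(\gamma x)\geq\frac{z.c}{o.c}\,h(x)-|z||r(x)|-M\norm\gamma\geq\norm\gamma\big(2\kappa\,h(x)-M_\kappa-M\big).
\]
So $B_0=(M_\kappa+M)/\kappa$ works.
\end{proof}

\subsection{Bounded height and Mordell--Lang}\label{ssec:ML}

\subsubsection{Proof of Theorem~\ref{thmi:BH}}\label{sssec:proofBH}
Heights for different ample classes are comparable, so we may use $h=o.H$.
Choose $\kappa$ and $B_0$ for which Proposition~\ref{prop:expansion} holds on both $C$ and $C'$.

Let $x\in C(\ok)$ and $y=\gamma x\in C'(\ok)$, with $\gamma C\neq C'$.
We are free to replace $(x,\gamma,y)$ by $(gx,g'\gamma g^{-1},g'y)$, where $g\in\Gamma_C$ and $g'\in\Gamma_{C'}$.
So we may assume that $\gamma$ has the smallest norm in its double coset $\Gamma_{C'}\gamma\Gamma_C$.
Then $\gamma$ is $C$-reduced and $\gamma^{-1}$ is $C'$-reduced.
The situation is now symmetric, so we may also assume that $h(x)\geq h(y)$.
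It remains to bound $h(x)$.

If $h(x)\geq B_0$, then Proposition~\ref{prop:expansion} gives
\[
h(x)\geq h(y)\geq\kappa\norm\gamma\,h(x),
\]
and hence $\norm\gamma\leq1/\kappa$.
There are finitely many such $\gamma$.
For each of them the set $C\cap\gamma^{-1}C'$ is finite, because $\gamma C\neq C'$.
Thus either $h(x)<B_0$, or $x$ lies in a finite set that depends only on $C$ and $C'$.
\qed

\begin{theorem}[Uniform Mordell--Lang]\label{thm:ML}
Let $C\subset X$ be an irreducible curve.
\begin{itemize}
\item[(i)] Fix $k$ as in \S\ref{sssec:field} and an integer $n\geq1$.
There is a finite set $\Sigma\subset C(\ok)$ such that, for every $p\in X(\ok)$ of degree at most $n$, the set $C\cap\Gamma p$ is empty, is a single $\Gamma_C$-orbit, or is contained in $\Gamma_C\Sigma$.
\item[(ii)] For every $p\in X(\bK)$, the set $C\cap\Gamma p$ is a finite union of $\Gamma_C$-orbits.
It is finite if $C^2>0$.
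\end{itemize}
\end{theorem}

\begin{proof}
Let $B$ be the constant of Theorem~\ref{thmi:BH} for the pair $(C,C)$.
Let $\Sigma$ be the set of points of $C(\ok)$ with degree at most $n$ and height at most $B$.
It is finite by (H3).

Suppose that $C\cap\Gamma p$ contains at least two $\Gamma_C$-orbits, and let $x$ be any of its points.
Then there is $\gamma\in\Gamma$ with $\gamma x\in C$ and $\gamma x\notin\Gamma_Cx$.
In particular $\gamma C\neq C$.
By Theorem~\ref{thmi:BH}, some $gx$ with $g\in\Gamma_C$ has height at most $B$.
This point has the same degree as $p$, so it lies in $\Sigma$.
This proves (i).

For (ii), enlarge $k$ so that $p\in X(k)$, apply (i), and recall that $\Gamma_C$ is finite when $C^2>0$.
\end{proof}

\section{Orbits and higher-dimensional subvarieties}\label{sec:HK}

\subsubsection*{Outline of section}
In higher dimension the height vector of a point of $Y$ need not follow a fixed direction.
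We replace \eqref{eq:neron} by a lower bound that holds for all the classes $\gamma^{-1}o/\norm\gamma$ at once, on an open subset of $Y$.

\subsection{Nondegenerate subvarieties}

\subsubsection{Setup}
Let $X$ have dimension $2n$, and let $Y$ be an irreducible subvariety of dimension $r\geq1$.
Recall that $Y$ is nondegenerate if $\alpha^r\cdot Y>0$ for every nonzero nef $\alpha\in V$ with $\alpha.\alpha=0$.

For example, let $Y$ be a complete intersection of ample divisors $A_1,\dots,A_{2n-r}$.
By the Fujiki relation, $\alpha^r\cdot Y$ is a positive multiple of a sum over all ways of pairing the classes $\alpha,\dots,\alpha,A_1,\dots,A_{2n-r}$.
Each term is a product of values of the form, and so is nonnegative.
If $r\leq n$, we can pair every copy of $\alpha$ with an ample class, and the corresponding term is positive.
So $Y$ is nondegenerate.

\begin{theorem}[Height inequality and non-density]\label{thm:HK}
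Let $Y$ be nondegenerate.
There is a dense Zariski open subset $Y^\circ\subset Y$ such that, for every $k$ as in \S\ref{sssec:field} over which it is defined, the following hold.
\begin{itemize}
\item[(i)] There are $\kappa,B_0>0$ such that $h(\gamma x)\geq\kappa\norm\gamma\,h(x)$ for all $\gamma\in\Gamma$ and all $x\in Y^\circ(\ok)$ with $h(x)\geq B_0$.
\item[(ii)] For $p\in X(\ok)$, the set $Y^\circ\cap\Gamma p$ is finite.
Its cardinality is bounded in terms of $X$, $Y$, $k$ and the degree of $p$.
\end{itemize}
In particular, $Y^\circ\cap\Gamma p$ is finite for every $p\in X(\bK)$.
\end{theorem}

\begin{proof}
Let $\Lambda\subset V$ be the closure of $\{\gamma^{-1}o/\norm\gamma\colon\gamma\in\Gamma\}$.
It is compact and consists of nef classes $D$ with $o.D\geq\frac12$.
The class $\gamma^{-1}o/\norm\gamma$ has square $\norm\gamma^{-2}$, so every element of $\Lambda$ is either ample or isotropic.
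By nondegeneracy, each of them restricts to a nef class on $Y$ with positive top self-intersection, hence to a big class \cite[\S2.2]{Laz}.

The classes in $V$ that are big on $Y$ form an open convex cone.
So $\Lambda$ lies in the convex hull of finitely many rational classes $D_j$ in that cone.
Choose a rational $\delta>0$ such that every $D_j-\delta L$ is big on $Y$.
Choose a nonzero section on $Y$ of a positive multiple of each of these classes, and let $Y^\circ$ be the complement of their zero sets.
By (H2) and convexity, there are $\kappa>0$ and $M'$ such that
\[
D.H(x)\geq2\kappa\,h(x)-M'\qquad\text{for all }D\in\Lambda,\ x\in Y^\circ(\ok).
\]
With \eqref{eq:main} this gives $h(\gamma x)\geq\norm\gamma\,(2\kappa\,h(x)-M'-M)$, which proves (i).

For (ii), suppose that $Y^\circ\cap\Gamma p$ contains a point $x$ with $h(x)\geq B_0$, and let $y=\gamma x$ be any point of this set.
Apply (i) to whichever of $x$ and $y$ has the larger height.
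We obtain $\norm\gamma\leq1/\kappa$, so the number of points $y$ is at most the number of such $\gamma$.
If there is no such point $x$, then all points of $Y^\circ\cap\Gamma p$ have height less than $B_0$, and (H3) applies.
The last assertion follows by enlarging $k$, since $Y^\circ$ was chosen independently of $k$.
\end{proof}

\section{Applications to stabilizers}\label{sec:applications}

\subsubsection*{Outline of section}
Again $X$ is a surface.
Theorem~\ref{thmi:spec} is read off from Theorem~\ref{thmi:BH} in \S\ref{ssec:spec}.
In \S\ref{ssec:fg} we show that heights stay bounded along the adapted word of an automorphism that fixes a point, and deduce Theorem~\ref{thmi:fg}.

\subsection{Specialization}\label{ssec:spec}

\begin{corollary}[Stabilizers along a curve]\label{cor:specialization}
Let $C$ be an irreducible curve with $C^2>0$.
The points of $C(\ok)$ that are fixed by some automorphism which does not fix $C$ pointwise form a set of bounded height.
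This set contains every point of $C(\ok)$ that is periodic for some automorphism of infinite order.
\end{corollary}

\begin{proof}
Let $\gamma x=x$, where $\gamma$ does not fix $C$ pointwise.
The group $\Gamma_C$ is finite, so the case $\gamma\in\Gamma_C$ accounts for finitely many points.
If $\gamma\notin\Gamma_C$, then Theorem~\ref{thmi:BH} bounds $h(gx)$ for some $g\in\Gamma_C$, and hence bounds $h(x)$.
For the last assertion, note that an element of infinite order has no nontrivial power in $\Gamma_C$.
\end{proof}

\subsection{Finite generation}\label{ssec:fg}

\subsubsection{Setup}
Let $U\subset X(\ok)$ be the $\Gamma$-invariant set of points that lie on no smooth rational curve.
Let $\Omega\subset V$ be the set of sums of an ample class and a nonnegative combination of smooth rational curves.
It is an open convex cone.
For $D\in\Omega$ and small $\delta>0$, the function $(D-\delta o).H$ is bounded below on $U$, by (H2).

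The cone $\Omega$ contains $\cA$.
Indeed, the irreducible curves orthogonal to a class $w\in\cA$ are finitely many smooth rational curves, with negative definite intersection matrix.
Some effective combination $Z$ of them is negative on each one, and $w-\eta Z$ is then ample for small $\eta>0$.

The compact set $\{w\in\cA\colon d(o,w)\leq R\}$ therefore lies in the convex hull of finitely many classes of $\Omega$.
Hence there are $\delta>0$ and $M''$ such that
\begin{equation}\label{eq:big}
w.H(x)\geq\delta\,h(x)-M''\qquad\text{for all }x\in U\text{ and }w\in\cA\text{ with }d(o,w)\leq R.
\end{equation}

\begin{proposition}[Heights along a loop]\label{prop:loop}
Let $p\in U$.
There is a constant $B(p)$ such that, if $\gamma p=p$ and $\gamma_0,\dots,\gamma_m$ are as in Proposition~\ref{prop:words}, then $h(\gamma_i^{-1}p)\leq B(p)$ for all $i$.
\end{proposition}

\begin{proof}
Put $x=\gamma_i^{-1}p$ and $t=t_i$.
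The geodesic from $o$ to $\gamma o$ is given by $z(t)=a\,o+b\,\gamma o$, where
\[
a=\frac{\sinh(T-t)}{\sinh T}\leq e^{-t},\qquad b=\frac{\sinh t}{\sinh T}\leq e^{-(T-t)}.
\]
The class $w=\gamma_i^{-1}z(t)$ is nef and lies within distance $R$ of $o$.
Both $\gamma_i$ and $\gamma^{-1}\gamma_i$ send $x$ to $p$, and their norms are at most $e^{t+R}$ and $e^{T-t+R}$ respectively.
Applying \eqref{eq:main} to these two elements, we get
\begin{align*}
w.H(x)&=a\,(\gamma_i^{-1}o).H(x)+b\,(\gamma_i^{-1}\gamma o).H(x)\\
&\leq a\big(h(p)+Me^{t+R}\big)+b\big(h(p)+Me^{T-t+R}\big)\\
&\leq2h(p)+2Me^R.
\end{align*}
Now \eqref{eq:big} bounds $h(x)$.
\end{proof}

\begin{theorem}[Finite generation of stabilizers]\label{thm:fg}
Let $p_1,\dots,p_n\in X(\bK)$ be distinct points, none of which lies on a smooth rational curve.
The subgroup $G\subset\Gamma$ that fixes each of them is finitely generated, and so is the automorphism group of the blow-up of $X$ at these points.
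\end{theorem}

\begin{proof}
Enlarge $k$ so that the points are $k$-rational, and let $\Gamma$ act diagonally on $X^n$.
Write $p=(p_1,\dots,p_n)$.
Let $\Sigma$ be the set of tuples in $\Gamma p$ whose $j$-th coordinate has height at most $\max(B(p_j),h(p_j))$ for every $j$.
It contains $p$ and is finite by (H3).
For each $x\in\Sigma$ choose $\tau_x\in\Gamma$ with $\tau_xx=p$, taking $\tau_p=1$.

Let $\gamma\in G$ lie outside the finite stabilizer of $o$, and let $\gamma=s_1\cdots s_m$ be an adapted word.
By Proposition~\ref{prop:loop}, the tuples $x_i=\gamma_i^{-1}p$ lie in $\Sigma$.
We have $x_0=x_m=p$ and $s_ix_i=x_{i-1}$.
Hence
\[
\gamma=\prod_{i=1}^m\tau_{x_{i-1}}\,s_i\,\tau_{x_i}^{-1},
\]
and every factor belongs to $G$.

The letters in $F$ give finitely many possible factors.
For the others, fix $x,x'\in\Sigma$, $E\in\cE_0$ and $\varphi\in F$; there are finitely many choices.
The elements $\tau_xs\tau_{x'}^{-1}$ with $s\in P_E\varphi$ and $sx'=x$, if there are any, form one coset of the subgroup
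\[
\tau_x\big(P_E\cap\Stab(x)\big)\tau_x^{-1}\subset G.
\]
This subgroup is finitely generated by Proposition~\ref{prop:cusp}(ii).
Thus $G$ is generated by finitely many elements together with finitely many finitely generated subgroups.

Finally, $X$ is the unique minimal model of the blow-up.
So the automorphism group of the blow-up is the stabilizer in $\Gamma$ of the set $\{p_1,\dots,p_n\}$, which contains $G$ with finite index.
\end{proof}

\end{document}
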